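\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mr}{\mathrm}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Ho}{H_{\mathrm{ord}}}
\newcommand{\up}{{\textstyle\prod_{\mathfrak U}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\tb}{\tilde\beta}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
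\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ann}{Ann}

\title{Vanishing of Non-critical Selmer Groups for Triple Products of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be the tensor product of the first $p$-adic cohomology groups of three non-CM, geometrically non-isogenous elliptic curves over a totally real field. For odd ordinary primes $p$ satisfying a mild condition, we prove Jannsen's conjecture that the second Galois cohomology of $V(r)$ vanishes for every $r\geq5$. Equivalently, the Bloch--Kato Selmer group of $V(4-r)$ is zero. A nonzero Selmer class would give an irreducible family of orthogonal Galois representations through an Eisenstein point. We show that such a family is automorphic, by level raising and level lowering on compact unitary Shimura varieties, and reach a contradiction on a definite orthogonal group in eight variables. No hypothesis on residual images is needed.
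\end{abstract}

\maketitle

\section{Introduction}

Let $E_1,E_2,E_3$ be elliptic curves over a totally real field $F$. Put $V_i=H^1(E_{i,\overline F},\Q_p)$ and $V=V_1\otimes V_2\otimes V_3$, so that $V$ is the part of $H^3(E_1\times E_2\times E_3)$ that does not come from a product of fewer curves. Let $S$ be a finite set of places containing those above $p\infty$ and those of bad reduction, and let $\Gamma_{F,S}$ be the Galois group with ramification restricted to $S$. Jannsen \cite{Jan} conjectured that $H^2(\Gamma_{F,S},H^i(X_{\overline F},\Q_p(r)))=0$ for every smooth projective $X$ and every $r>i+1$. For $V$ this is the range $r\geq5$. By global duality the conjecture then says that $H^1_f(F,V(4-r))=0$, which is what Bloch and Kato \cite{BK} predict from the convergence of the Euler product $L(V,r)$. None of these $L$-values is critical.

For a motive of this kind one can ask for three things, in increasing order of strength.
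\begin{enumerate}
\item The group $H^2$ vanishes for all but finitely many $r$. This is the weak Leopoldt conjecture.
\item It vanishes for every $r$ in Jannsen's range.
\item Its integral version has the order predicted by the Tamagawa number conjecture.
\end{enumerate}

For a point, (2) is a theorem of Soul\'e \cite{Sou}. For modular forms over $\Q$, Kato's Euler system gives (1), but it does not locate the possible exceptions \cite{Kat}. The Euler system of \cite{KLZ} bounds Selmer groups of a product of two modular forms. For a product of three, the results we know of concern the central twist $V(2)$; see the work of Liu \cite{Liu} and Wang \cite{Wan} on diagonal cycles. Deformation theory gives a different source of vanishing theorems, for adjoint representations, which have weight zero; the most general are those of Newton--Thorne \cite{NT} and A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW}. Deformations of Eisenstein points, as in \cite{BC}, do see representations of nonzero weight, but they have mostly served to construct Selmer classes. We use them to show that classes do not exist.

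\begin{thm}\label{main}
Assume that $E_1,E_2,E_3$ have no complex multiplication and are pairwise non-isogenous over $\overline F$. Let $p$ be an odd prime such that, at every $v\mid p$,
\begin{itemize}
\item the three curves have good ordinary reduction, and
\item the reductions of $E_2$ and $E_3$ are not isogenous over $\overline{\mathbb F}_p$.
\end{itemize}
Then for every integer $r\geq5$,
\[
H^1_f(F,V(4-r))=0,\qquad H^2(\Gamma_{F,S},V(r))=0,\qquad \dim H^1(\Gamma_{F,S},V(r))=4[F:\Q].
\]
\end{thm}

When $F=\Q$, the conditions on $p$ hold for a set of primes of density one. To our knowledge even (1) was not known for $V$. The proof uses the endoscopic classification in the forms \cite{KMSW} and \cite{Tai}. The last inputs to that classification are supplied by the preprints \cite{AGIKMS} and \cite{HD}, on which our theorem therefore depends.

\begin{rmk}
The Hodge--Tate weights of $V$ have multiplicities $1,3,3,1$, and each $V_i\otimes V_j$ has a repeated weight as well. So none of these belongs to a regular algebraic representation of a general linear group. However, $V(4-r)$ occurs in the adjoint representation of
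\[
V_1(r-2)\oplus (V_2\otimes V_3)(1)\oplus V_1(3-r),
\]
whose weights are $\pm(r-2),\pm(r-3),\pm1,0,0$. These weights are singular for $\mr{GL}_8$, but they are regular for $\mr{SO}_8$ exactly when $r\geq5$. We therefore do the geometry on a unitary group, in ordinary families, and appeal to classicality only on an orthogonal group.
\end{rmk}

The argument has three steps. First, a nonzero Selmer class forces the representation in the remark to deform to an irreducible ordinary family (Proposition \ref{family}). Second, any such family is automorphic (Theorem \ref{automorphy}). Third, Hida theory then puts a non-unitary Satake parameter into the spectrum of a definite group, which is absurd.

Most of the work lies in the second step. We patch at a reducible point in characteristic zero, using ultrafilters as in \cite{Sch,Pan,NT} and the ultraprimes of Sweeting \cite{Swe}; see also \cite{Tho}. We add level-raising primes of the kind used by Ramakrishna \cite{Ram} until the surviving obstructions become quadrics of large rank, which makes the deformation ring a domain. Auxiliary primes are used for the related purpose of making the reducible locus small by Dotto and Thorne \cite{DT}, following Skinner and Wiles \cite{SW}. We add and remove our primes by means of versions of Ihara's lemma and Mazur's principle. For these results modulo $p$ on unitary groups, see Boyer \cite{Boy} and Yang \cite{Yan}.

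Frobenius elements are geometric. We write $\eps$ for the cyclotomic character and give it Hodge--Tate weight $-1$. The dimension of $H^i$ is denoted $h^i$.

\section{Setup and first reductions}

Put $m=r-3\geq2$ and $w=2m+1$, and set
\[
A=V_2\otimes V_3(1),\qquad B_+=V_1(-m),\qquad B_-=B_+^\vee,\qquad \rho'_0=B_-\oplus A\oplus B_+ .
\]
The summands of $\rho_0'$ are pure of weights $-w,0,w$, and $\rho_0'$ takes values in $\mr{SO}_8(\Q_p)$. Let $W=\Hom(A,B_+)=V(4-r)$.

The Hodge--Tate weights of $W$ are positive, and its Frobenius weights at any $v\nmid p$ are at least $w-3>0$. Hence $H^0(F_v,W)=H^1_f(F_v,W)=0$ for all finite $v$, and $H^2(\Gamma_{F,S},V(r))$ is dual to $H^1_f(F,W)$. By the Euler characteristic formula, Theorem \ref{main} reduces to the vanishing of $H^1_f(F,W)$. This may be checked after a finite extension. By potential modularity \cite[\S5.4]{BLGGT}, we may assume that the $E_i$ are modular and semistable.

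We make the following choices.
\begin{itemize}
\item $K_0$ is an imaginary quadratic field in which $p=\mf p\mf p^c$ and all primes of bad reduction split.
\item $\psi\colon\Gamma_{K_0}\to1+p\Z_p$ is a crystalline character, unramified outside $p$, with $\psi\psi^c=1$ and with Hodge--Tate weight $h>m+1$ at $\mf p$.
\item $\rho_\flat$ is a nonsplit extension $0\to\Q_p\to\rho_\flat\to\eps^{-w}\to0$ of representations of $\Gamma_\Q$, unramified outside $p$.
\item $L$ is the Galois closure over $\Q$ of the extension of $FK_0$ cut out by the $V_i$, $\psi$ and $\rho_\flat$.
\item $M_0$ is a real quadratic field ramified at a prime that is unramified in $L$.
\end{itemize}
We replace $F$ by $FM_0$ and put $K=FK_0$. Thus $d=[F:\Q]$ is even. We enlarge $S$ to contain the places ramified in $K$ and one further split place, used to make levels neat. By the open image theorems of Serre and Ribet, the commutator subgroup of $\Gamma_K$ has open image in $\prod_i\mr{SL}(V_i)$. The pair $(\eps,\psi)$ has open image in $(\Z_p^\times)^2$.

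Let $\rho_0=\rho_0'|_{\Gamma_K}\oplus\psi$. Its four constituents are absolutely irreducible and distinct. Fix a complex conjugation $c$ and put $\gamma^*=c\gamma^{-1}c$. We call a representation $\rho$ of $\Gamma_K$ \emph{polarized} if $\rho(\gamma^*)$ is the adjoint of $\rho(\gamma)$ for a perfect symmetric form. The restriction of an orthogonal representation of $\Gamma_F$ is polarized, and so is $\rho_0$. Polarized lifts are controlled by $\ad\rho_0$, on which $c$ acts by minus the adjoint \cite[\S2]{CHT}. As a $\Gamma_F$-module,
\[
\ad\rho_0=\mf a\oplus\mf o\oplus\mf z,\qquad \mf a=\End\rho_0',\quad \mf z=\End\psi,\quad \mf o=\bigoplus_{b\in\{A,B_+,B_-\}}\Ind_K^F\Hom(\psi,b).
\]
The three summands of $\mf o$ are absolutely irreducible and distinct. The fixed space of a complex conjugation in $\ad\rho_0$ has dimension $36$.

At a place above $\mf p$, each $V_i$ has an unramified line. Order the constituents as $B_-,A,B_+,\psi$ and refine by these lines, lexicographically in the case of $A$, with $V_2$ first. We get a full flag whose characters $\chi_1,\dots,\chi_9$ have Hodge--Tate weights
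\[
-m-1,\ -m,\ -1,\ 0,\ 0,\ 1,\ m,\ m+1,\ h.
\]
The $\chi_i$ are distinct; for $\chi_4$ and $\chi_5$ this is the hypothesis on $E_2$ and $E_3$. No ratio $\chi_i/\chi_j$ equals $\eps$, by purity.

All lifts of $\rho_0$, and all orthogonal lifts of $\rho_0'$, will satisfy the following \emph{standard conditions} at $S$. Above $p$, the flag lifts. Away from $p$, the restriction to inertia is conjugate to the constant lift; by purity this is automatic at places of good reduction. These conditions are formally smooth. Their tangent spaces $\mc L_v$ have dimension $h^0_v$ for $v\nmid p$, and $h^0_v+[F_v:\Q_p]\dim\mf b$ for $v\mid p$, where $\mf b$ is a Borel subalgebra.

Coefficient rings for lifts are complete Noetherian local $\Q_p$-algebras with residue field $\Q_p$. Since $\rho_0$ and $\rho_0'$ have automorphisms, we work with versal rings. Let $\mc Z$ be the stabilizer of the representation in the orthogonal group; its identity component is $\Gm$. A versal ring $R$ can be taken to be a $\mc Z$-stable slice in the framed ring. Then $R^{\mc Z}$ is topologically generated by traces, by Luna's slice theorem and \cite{Pro}. If $C$ is a $\Gm$-stable domain quotient of $R$ with weights of both signs, then $\dim C^{\Gm}=\dim C-1$.

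\begin{lemma}\label{graph}
Let $\rho$ be a lift of $\rho_0$ or $\rho'_0|_{\Gamma_K}$ to a domain $C$. For constituents $a\neq b$, draw an arrow $a\to b$ if some tangent vector of $C$ has a nonzero component in $H^1(\Hom(a,b))$. If the resulting graph is strongly connected, then $\rho$ is absolutely irreducible over $\Frac C$.
\end{lemma}

\begin{proof}
After conjugation, the image of the group algebra contains the block diagonal matrices. So an invariant subspace is a sum of blocks. An arrow $a\to b$ shows that the corresponding off-diagonal block is not identically zero.
\end{proof}

The next proposition is the only place where the Selmer class is used.

\begin{prop}\label{family}
Suppose that $H^1_f(F,W)\neq0$. Then there are a domain $C$ and a lift $\rho'\colon\Gamma_{F,S}\to\mr{SO}_8(C)$ of $\rho_0'$, satisfying the standard conditions, with two properties: $\rho'|_{\Gamma_K}$ is absolutely irreducible over $\Frac C$, and its traces generate a closed subalgebra of dimension at least $4d$.
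\end{prop}

\begin{proof}
The action of $\Gm$ grades the adjoint representation:
\[
\mf{so}_8=\eps^{w}\oplus W^\vee\oplus\mf l\oplus W\oplus\eps^{-w},\qquad \mf l=\Q_p\oplus\textstyle\bigoplus_i\ad^0V_i .
\]
Give the coordinates on the Selmer groups of these five summands the weights $-2,\dots,2$. The versal deformation space $\mc X$ is cut out of a formal affine space by homogeneous equations without linear terms. The number of equations of each weight is at most the dimension of the corresponding dual Selmer group. By the Greenberg--Wiles formula, the number of variables exceeds the number of equations by at least $1+16d-12d=4d+1$.

The Selmer group of $W$ is $H^1_f(F,W)\neq0$, and that of $\eps^w$ has dimension at least $d$. The Selmer group of $\eps^{-w}$ vanishes by Soul\'e's theorem, and so does its dual, by the Greenberg--Wiles formula. So there are no equations of weight at least $2$ or less than $-2$. Hence $\mc X$ contains every coordinate axis of weight $1$ or $-2$.

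Let $\mc X^+$ be the closed subset where the coordinates of negative weight vanish, and define $\mc X^-$ similarly. We have just seen that neither contains the other. Their intersection has dimension at most that of the Selmer group of $\mf l$. Each $\ad^0V_i$ contributes at most $d$ to this group, because a class that does not move the weight lies in $H^1_f(F,\ad^0V_i)$, which is zero by \cite[Theorem B]{NT}. The summand $\Q_p$ contributes at most $d-1$, since $F$ has a unit of infinite order. Thus $\dim(\mc X^+\cap\mc X^-)\leq4d-1$.

By Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme 2.1]{SGA}, the space $\mc X$ is connected in dimension $4d$. So $\mc X\neq\mc X^+\cup\mc X^-$. Let $\Spec C$ be an irreducible component contained in neither. It is $\Gm$-stable, of dimension at least $4d+1$.

Its tangent space has a part of weight $1$, giving arrows $B_-\to A\to B_+$. It also has a part of negative weight, giving $B_+\to A\to B_-$ or $B_+\to B_-$. Lemma \ref{graph} gives irreducibility. Finally $\dim C^{\Gm}\geq4d$, and $C^{\Gm}$ is finite over the subalgebra generated by traces on $\Gamma_K$, because squares of elements of $\Gamma_F$ lie in $\Gamma_K$.
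\end{proof}

We turn to the automorphic side. Let $G$ be a unitary group in nine variables for $K/F$, of signature $(8,1)$ at one real place and definite at the others. Its Shimura varieties $X$ are projective of dimension $8$ over $K$. We twist their cohomology by $\Q_p(4)$, and we scale the Hecke operators to match.

The tame level is hyperspecial outside $S$. At a place of bad reduction it is the parahoric whose blocks form the partition dual to the Jordan type of inertia in $\rho_0$. A generic representation has invariants under this parahoric exactly when its inertia is unipotent and lies in the closure of that Jordan class. At the other places of $S$ we take the level neat, and small enough that every tempered representation whose parameter is unramified over $K$ has invariants.

Let $\xi_0$ be the character of $((\mc O_F\otimes\Z_p)^\times)^9$ given by the $\chi_i$ on inertia, and let $\Lambda$ be the corresponding local factor of the Iwasawa algebra. Call a point $\xi$ of $\Lambda$ \emph{dominant} if it is algebraic with strictly increasing Hodge--Tate weights. The point $\xi_0$ is not dominant.

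A finite-length $\Lambda$-module $N$ defines a local system at level $\Gamma_0(p^k)$ for large $k$. The ordinary part $\Ho^i(N)$ of its cohomology is independent of $k$. We extend this functor to finite $\Lambda$-modules by inverse limits. It is represented by a perfect complex, and for dominant $\xi$ the group $\Ho^i(\xi)$ is the ordinary cohomology of the algebraic local system of that weight (Hida \cite{Hid}; see \cite[\S6]{KT} for complexes).

Let $\T$ be the polynomial $\Lambda$-algebra on the Hecke operators at split places outside $S$ and on the operators $U_p$ and their inverses. It carries Hecke polynomials $\Theta_v(y)$ of degree $9$ and universal characters $\chi_i$ of the Weil groups above $\mf p$. A lift of $\rho_0$ with its flags defines a homomorphism from $\T$. We write $x\colon\T\to\Z_p$ for the one defined by $\rho_0$.

Fix a degree one prime $u$ of $K$, whose residue characteristic $q_u$ is unramified in $K$ and lies below no place of $S$. Put
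\[
\theta=\mr{Res}\bigl(\Theta_u(y),\Theta_u(q_uy)\bigr)^4\in\T .
\]
By purity no two eigenvalues of $\rho_0(\mr{Frob}_u)$ have ratio $q_u$, so $x(\theta)\neq0$.

Call an eigensystem $z$ \emph{classical} if it occurs in $\Ho^8(\xi)\otimes\Qpb$ for a dominant $\xi$ and satisfies $z(\theta)\neq0$. We allow extra level away from $u$ here. The Arthur parameter of such a $z$ is generic. So $z$ comes from an isobaric sum $\Pi_z$ of conjugate self-dual cuspidal representations, with the same components at split places \cite{KMSW}. There is an associated semisimple Galois representation $\rho_z$. It is polarized \cite{BCsign}, it satisfies local--global compatibility \cite{Car}, and it is ordinary \cite{Ger}. Thus, above $\mf p$,
\begin{equation}\label{ordinary}
\det(y-\rho_z(g))=\prod_i(y-\chi_i(g)),\qquad (\rho_z(g_1)-\chi_1(g_1))\cdots(\rho_z(g_9)-\chi_9(g_9))=0
\end{equation}
for all $g,g_1,\dots,g_9$. We can now state our automorphy theorem. Let $\psi^{\mr{univ}}$ be the universal deformation of $\psi$ with $\psi\psi^c=1$; it has $d$ variables.

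\begin{thm}\label{automorphy}
Let $\rho'$ be a polarized lift of $\rho_0'|_{\Gamma_K}$ to a domain $C$, unramified outside $S$ and satisfying the standard conditions. Assume that $\rho'$ is absolutely irreducible over $\Frac C$. Then the homomorphism $\T\to C[[y_1,\dots,y_d]]$ defined by $\rho'\oplus\psi^{\mr{univ}}$ kills the annihilator of $\Ho^8(\Lambda)$.
\end{thm}

Our patched modules will not be finitely generated. The next two lemmas replace the usual arguments about supports; they are variants of facts about Hochster's solid modules \cite{Hoc}.

\begin{lemma}\label{solid}
Let $\mc T$ be a local ring whose maximal ideal $\mf m$ is finitely generated and whose completion $\widehat{\mc T}$ has dimension at most $g$. Let $M$ be a $\mc T$-module such that $M\neq\mf mM$ and $\mf m$ contains an $M$-regular sequence of length $g$. Then there are a prime $\mf q$ with $\dim\widehat{\mc T}/\mf q=g$ and a nonzero $\mc T$-linear map $M\to\widehat{\mc T}/\mf q$.
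\end{lemma}

\begin{proof}
By Nakayama's lemma, $\mf m$ is the radical of an ideal with $g$ generators. So \v{C}ech local cohomology $H^i_{\mf m}$ vanishes for $i>g$. The regular sequence gives $H^i_{\mf m}(M)=0$ for $i<g$. Since $M\neq\mf mM$, the Koszul homology of $M$ is nonzero, and hence so is its local cohomology. Therefore
\[
0\neq H^g_{\mf m}(M)=M\otimes_{\mc T}H^g_{\mf m}(\widehat{\mc T}).
\]
Matlis duality gives a nonzero map from $M$ to the canonical module of $\widehat{\mc T}$. Its image generates a finite module all of whose associated primes have dimension $g$. For such a prime $\mf q$, this module has a nonzero map to $\widehat{\mc T}/\mf q$.
\end{proof}

\begin{lemma}\label{specialize}
Let $R\to C$ be a homomorphism of Noetherian domains. Let $\mc E$ be a ring acting $R$-linearly on $R^n$, and let $M$ be an $\mc E$-module. If $\Hom_{\mc E}(M,R^n)\neq0$, then $\Hom_{\mc E}(M,C^n)\neq0$.
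\end{lemma}

\begin{proof}
A nonzero map lands in $J\otimes R^n$, where $J$ is the ideal generated by the coordinates of its values. As $J$ is finite and faithful, there is a nonzero $R$-linear map $J\to C$. Compose with it.
\end{proof}

\section{Auxiliary primes}\label{primes}

Fix a nonprincipal ultrafilter $\mf U$ on the positive integers; ``almost all $n$'' and limits refer to $\mf U$. An \emph{ultraprime} is a sequence of primes $v=(v_n)$ whose residue characteristics tend to infinity. We write $q=q_v\in\Z_p^\times$ for the limit of their norms.

For a finite set $\Sigma$ of ultraprimes, let $\Gamma_\Sigma$ be the completion of $\up\Gamma_{F,S\cup\Sigma_n}$ with respect to ultraproducts of open normal subgroups of bounded index. It surjects onto $\Gamma_{F,S}$. Call a continuous $\Q_p$-representation of $\Gamma_\Sigma$ \emph{admissible} if its constituents come from $\Gamma_{F,S}$. On such a representation, the local group at $v\in\Sigma$ acts through a Frobenius element $\phi_v$ and a pro-$p$ inertia generator $\tau_v$, with $\phi_v^{-1}\tau_v\phi_v=\tau_v^{q}$. For local conditions $\mc L$, let $h^1_{\mc L}$ be the dimension of the Selmer group and $h^2_{\mc L}$ that of the dual Selmer group.

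\begin{lemma}\label{duality}
The following hold for $\Gamma_\Sigma$, and likewise with $\Q$ in place of $F$.
\begin{enumerate}
\item For admissible $Y$, global reciprocity holds, and
\[
h^1_{\mc L}(Y)-h^2_{\mc L}(Y)=h^0(Y)-h^0(Y^\vee(1))+\sum_{v\in S\cup\Sigma}\bigl(\dim\mc L_v-h^0_v(Y)\bigr).
\]
\item A deformation problem with formally smooth local conditions has a versal ring with $h^1_{\mc L}$ generators and at most $h^2_{\mc L}$ relations. If some conditions are not smooth, the problem framed at those places has at most $h^2_{\mc L}$ relations over the local lifting rings, where now $\mc L_v=0$ at those places.
\item In any $p$-adic Lie quotient of $\Gamma_\Sigma$, every element coming from $\Gamma_K$ is the Frobenius of a new degree one ultraprime of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be a finite subquotient of a lattice in $Y$. The action on $N$ is an ultraproduct of actions of the groups $\Gamma_{F,S\cup\Sigma_n}$. By d\'evissage, the orders of the groups $H^1(\Gamma_{F,S\cup\Sigma_n},N)$ are bounded in terms of $|\Sigma|$ and the constituents of $N$. Their ultraproduct is $H^1(\Gamma_\Sigma,N)$. The group $H^2(\Gamma_\Sigma,N)$ injects into the corresponding ultraproduct, because splittings of an extension for almost all $n$ assemble to a splitting. The local groups and pairings agree for almost all $n$; compare \cite[\S2]{Swe}.

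So Poitou--Tate duality for $H^1$ and the Greenberg--Wiles formula hold for $N$. Moreover the locally trivial part of $H^2(\Gamma_\Sigma,N)$ embeds in the dual of the locally trivial part of $H^1(\Gamma_\Sigma,N^\vee(1))$. Passing to the limit over $N$ gives (1), and also the inputs to the usual proof of (2). Part (3) is the Chebotarev theorem, applied for each $n$ to finer and finer finite quotients.
\end{proof}

Our first primes make an Eisenstein series cuspidal, as in \cite{Maz}. We need actual eigenforms close to the Eisenstein series. We get them by lifting, in the manner of \cite{FKP}, with the device of a second prime from \cite{KLR}.

\begin{prop}\label{eisenstein}
There is a set of one or two ultraprimes $\ell_i$ of $\Q$ with the following properties. Each Frobenius $\phi_{\ell_i}$ acts as complex conjugation on $L$ and nontrivially on $M_0$. For almost all $n$ there is a $p$-ordinary newform $f_n$ with coefficients in $\Q_p$, of weight $w+1$, trivial character and level $\prod_i\ell_{i,n}$. The Galois representations of the $f_n$ converge uniformly to $\rho_\flat$.
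\end{prop}

\begin{proof}
The module $\mf s=\ad^0\rho_\flat$ is uniserial, with successive pieces $\eps^w,\Q_p,\eps^{-w}$ starting from the socle. By Soul\'e's theorem $H^1_f(\Q,\eps^{-w})=0$, and $H^1_f(\Q,\eps^w)$ is spanned by the class of $\rho_\flat$. Hence $H^1_f(\Q,\mf s)=0$, and $H^1_f(\Q,\mf s(1))=0$ by the Greenberg--Wiles formula.

Let $\ell$ be an ultraprime with Frobenius as in the statement. Then $q=-1$, and $\rho_\flat(\phi_\ell)$ has eigenvalues $\beta=1$ and $\alpha=-1$. Let $N$ be a nonzero nilpotent map from the $\beta$-line to the $\alpha$-line; it generates $\mf s$. Call a lift \emph{Steinberg} at $\ell$ if its Frobenius eigenvalues satisfy $q\ta=\tb$ and $\tau_\ell-1$ is a multiple of $N$ in an eigenbasis. The tangent space to this condition is the line spanned by the cocycle $\phi_\ell\mapsto0$, $\tau_\ell\mapsto N$.

We claim that the Steinberg Selmer group of $\mf s$ vanishes for a suitable set of one or two such primes. Choose any $\ell_1$. If the group is nonzero, it is spanned by one class $\kappa$, and its dual by one class $\kappa'$. Both are ramified at $\ell_1$. Let $\Gamma'$ be the subgroup fixing $LM_0$; it contains $\tau_{\ell_1}$. So $\kappa(\Gamma')$ spans $\mf s$, and the span of $\kappa'(\Gamma')$ contains the socle of $\mf s(1)$, which pairs nontrivially with $N$.

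We can therefore choose $\ell_2$ with Frobenius in $\phi_{\ell_1}\Gamma'$ so that $\kappa$ is nonzero at $\ell_2$ and $\kappa'(\phi_{\ell_2})$ pairs nontrivially with $N$. By reciprocity with $\kappa'$, a Steinberg class for $\{\ell_1,\ell_2\}$ is trivial at $\ell_2$. It is then a multiple of $\kappa$, and hence zero. This proves the claim.

Fix a lattice in $\rho_\flat$. For each $n$, consider the framed lifts over $\Z_p$-algebras of its reduction that have determinant $\eps^{-w}$ and satisfy the following conditions: ordinary and crystalline of weights $0,w$ at $p$; Steinberg at the $\ell_{i,n}$; unrestricted at one fixed prime $\ell_0$; unramified elsewhere. The Steinberg lifting rings are formally smooth, because $p$ is odd.

By \cite[Proposition 4.1.5]{Kis}, the universal ring has the form $R_p[[X_1,\dots,X_a]]/(F_{1,n},\dots,F_{b,n})$. Here $R_p$ is the local ring at $p$, whose generic fibre is smooth, and $\dim R_p[1/p]+a-b$ is the number of framing variables. We may take $a$ and $b$ independent of $n$. By compactness, $F_{k,n}$ tends to a limit $F_k$.

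The representation $\rho_\flat$ is a zero of the $F_k$. By the claim, the tangent space there consists of changes of framing, so the Jacobian of the $F_k$ has rank $b$. The implicit function theorem gives $\Z_p$-valued zeros $\rho_n$ of the $F_{k,n}$ tending to $\rho_\flat$.

For almost all $n$ these are unramified at $\ell_0$, since all local deformations of $\rho_\flat$ there are unramified. If $\rho_n$ were reducible, its semisimplification would be $1\oplus\eps^{-w}$, and the Steinberg relation would read $\ell_{1,n}^{w+1}=1$. So $\rho_n$ is irreducible. It is odd and ordinary, and its two residual characters are distinct at $p$. By the main theorem of \cite{SW} it is modular. The Steinberg relation and the Ramanujan bound force it to ramify at each $\ell_{i,n}$.
\end{proof}

Let $D$ be the set of ultraprimes of $F$ above the $\ell_i$. They have residue degree two and split in $K$. At each of them $q=1$ and $\rho_0$ is trivial. We need two more kinds of primes.

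\begin{defn}
Let $v$ be a degree one ultraprime of $K$.
\begin{itemize}
\item It is a \emph{Taylor--Wiles prime} if $q=1$ and $\alpha=\psi(\phi_v)$ is a simple eigenvalue of $\rho_0(\phi_v)$.
\item It is a \emph{link prime of type $a\to b$} if the following hold. The number $q$ is not a root of unity. The eigenvalues of $\rho_0(\phi_v)$ are distinct and lie in $\Q_p$. Exactly one pair of them satisfies $\beta=q\alpha$. The eigenvalue $\beta$ belongs to the constituent $a$, the eigenvalue $\alpha$ belongs to $b$, and exactly one of $a,b$ is $\psi$.
\end{itemize}
A set of link primes is \emph{balanced} if types $a\to b$ and $b\to a$ occur equally often.
\end{defn}

Link primes of all six types exist. Indeed, take $\phi_v$ close to $1$, so that the logarithms of its eigenvalues on $\rho_0'$ are $\pm u_2\pm u_3$ and $\pm\frac w2\log q\pm u_1$, with $u_1,u_2,u_3,\log q$ linearly independent over $\Q$. Then take $\log\psi(\phi_v)$ to differ from one of these by $\pm\log q$. There is no other coincidence, as $w\geq5$. If $v$ has type $a\to b$, then $v^c$ has type $b^\vee\to a^\vee$, where we read $\psi^\vee$ as $\psi$.

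For a lift of $\rho_0$, write $\ta,\tb$ for the eigenvalues of $\phi_v$ lifting $\alpha,\beta$. At a link prime put $x_v=q\ta-\tb$. Given a set $P$ of Taylor--Wiles primes and a set $Q$ of link primes, let $\Sigma=D\cup P\cup Q$. Let $R$ be the versal ring for polarized lifts of $\rho_0$, over $\Gamma_\Sigma$, that satisfy the standard conditions and the following ones.
\begin{itemize}
\item At $v\in P\cup Q$ we have $(\phi_v-\ta)(\tau_v-1)=0$. At $v\in Q$ we also have $x_v=0$.
\item At $v\in D$, the pair $(\phi_v,\tau_v)$ lies on the reduced variety of commuting pairs.
\end{itemize}
At $v\in P$ this says that inertia acts only on the $\ta$-line; the condition is smooth, with $\dim\mc L_v=h^0_v+1$. At $v\in Q$ it says that $\tau_v-1$ is a map from the $\tb$-line to the $\ta$-line and $\tb=q\ta$; the condition is smooth, with $\dim\mc L_v=h^0_v$.

Let $R_0$ be the quotient of $R$ on which the lift is trivial at $D$, and let $\mc L$ denote its tangent conditions. Put
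\[
g=9d+|P|+9|D|.
\]
Lemma \ref{duality} gives $h^1_{\mc L}(\ad\rho_0)-h^2_{\mc L}(\ad\rho_0)=g+1-90|D|$. Let $\mc L^+$ be obtained from $\mc L$ by removing the conditions at $Q$. It respects the decomposition $\mf a\oplus\mf o\oplus\mf z$. It agrees with $\mc L$ on $\mf o$, while on $\mf a\oplus\mf z$ the two differ by the linearized equations $x_v=0$.

Let $\rho'$ and $C$ be as in Theorem \ref{automorphy}. Let $H_P=H^1(\Gamma_P,\mf z)$, which has dimension at least $d+|P|$. Over $C_P=C[[H_P^\vee]]$ we have the universal deformation $\psi_P$ of $\psi$ ramified at $P$, and hence the lift $\rho'\oplus\psi_P$ of $\rho_0$.

\begin{prop}\label{choice}
There is a set $P$ with the following property. For every nonzero $t\in C_P$ there is a balanced set $Q$ such that:
\begin{enumerate}
\item $C_P/(x_v:v\in Q)$ is a domain in which $t$ is nonzero;
\item each summand of $\mf o$ has a nonzero Selmer group;
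\item $R_0$ is a domain, cut out of a power series ring in $h^1_{\mc L}(\ad\rho_0)$ variables by a regular sequence of length $h^2_{\mc L}(\ad\rho_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Below we construct $Q$ with $|Q|$ bounded in terms of $D$ alone. So we may choose $P$ first, with $|P|\geq|D|+|Q|+3$. We also arrange that no nonzero class in $H^1(\Gamma_D,\mf z(1))$ is trivial at every prime of $P$. This is possible because such a class is nonzero on the kernel of $(\rho_0,\eps)$, by the weight argument in Step 2. Then $h^2_{\mc L^+}(\mf z)=0$ for every $Q$.

\emph{Step 1: many classes in $\mf o$.} Put $\nu=2h^1(\Gamma_D,\mf a(1))+1$. For the summand $\Ind\Hom(\psi,b)$, the difference $h^1_{\mc L}-h^2_{\mc L}$ is at least $-8|D|$, and a link prime of type $\psi\to b$ raises it by one. Choose a set $Q_1$ of link primes so that each summand has Selmer dimension at least $\nu$. This gives (2). Let $\mc B\subset H^1_{\mc L}(\mf o)$ be a subspace of dimension $\nu$ that projects injectively to each of the three summands.

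The space $\mc B$ defines a lift over the square-zero extension $\Q_p\oplus\mc B^\vee$. Conjugation by the sign on $\psi$, combined with $-1$ on $\mc B$, splits its adjoint representation in two. One part is an extension of $\mf o$ by $(\mf a\oplus\mf z)\otimes\mc B^\vee$. Dividing by $\mf z\otimes\mc B^\vee$ gives
\begin{equation}\label{Y}
0\to\mf a\otimes\mc B^\vee\to Y\to\mf o\to0 .
\end{equation}
Give $Y$ no condition at $Q$. Elsewhere, give it the cocycles induced by those tangent to the local conditions for $R_0$ at this lift. With $\mc L^+$ on the outer terms, the spaces of allowed local cocycles form short exact sequences. This follows from smoothness away from $Q$, and from the vanishing of the local $H^2$ of $\mf a$ at $Q$.

\emph{Step 2: killing the dual Selmer group of $Y$.} We claim that the socle of $Y^\vee(1)$ is $\mf o(1)$. Let $N$ be a simple submodule of the quotient $\mf a(1)\otimes\mc B$. The pullback of the extension to $N$ is the image of the tautological class in $H^1(\mf o\otimes\mc B^\vee)$ under the map
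\[
\mf o\otimes\mc B^\vee\to\Hom(N,\mf o(1))
\]
given by the bracket. This is a map of semisimple modules, and it is nonzero because $\mf a$ acts faithfully on $\mf o$. By the choice of $\mc B$, the tautological class survives in every simple quotient of $\mf o\otimes\mc B^\vee$. So the pullback does not split, which proves the claim.

Let $\Gamma'$ be the kernel of the action on $Y$, $\rho_0$ and $\eps$. A Frobenius element at $u$ acts on the Lie algebra of the quotient by $\Gamma'$ with weights in $\{0,\pm w\}$. It acts on $Y^\vee(1)$ with weights in $\{-2,\pm w-2,\pm2w-2\}$. These sets are disjoint, so by Lazard's comparison with Lie algebra cohomology the quotient group has no $H^1$ with coefficients in $Y^\vee(1)$.

Hence, for nonzero $\kappa\in H^1(\Gamma_{D\cup Q_1},Y^\vee(1))$, the span of $\kappa(\Gamma')$ contains a summand of $\mf o(1)$. Let $\sigma$ be a link Frobenius that fixes a line in this summand. That line injects into the $\sigma$-coinvariants of $Y^\vee(1)$. So $\kappa$ is nonzero at any prime whose Frobenius lies in a certain dense open subset of $\sigma\Gamma'$.

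Add such primes until no nonzero $\kappa$ is trivial at all of them, and then add primes to make the set balanced. Call the result $Q$. Its size is bounded in terms of $D$. The dual Selmer group of $Y$ now vanishes, and so does that of $\mf o$, which embeds in it.

\emph{Step 3: a refinement of the choices.} Each prime of $Q$ was chosen with Frobenius in a dense open subset of a coset of $\Gamma'$ (for $Q_1$, omit $Y$ from the definition of $\Gamma'$). An element of $H_P$ that vanishes on $\Gamma'$ is a multiple of $\log\psi$.

Consider the subspace of $H_P$ that vanishes at the Frobenius elements of $D$ and of the link primes already chosen. It has dimension at least $3$. So the allowed choices of the next prime $v$ give infinitely many pairwise non-proportional linear forms $\eta\mapsto\eta(\phi_v)$ on it.

Up to a unit, this form is the linear term of $x_v$ in the variables $H_P^\vee$. Thus we get infinitely many distinct principal primes $(x_v)$ in the current quotient of $C_P$, and each has a power series ring over $C$ as its quotient. Only finitely many of them contain $t$. Choosing $v$ outside these, at every stage, gives (1).

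It also makes the linearized equations $x_v=0$ independent on $H^1_{\mc L^+}(\mf z)$. Hence imposing them does not enlarge the dual Selmer group, and
\[
\delta:=h^2_{\mc L}(\ad\rho_0)=h^2_{\mc L^+}(\mf a)\leq(\nu-1)/2 .
\]

\emph{Step 4: the relations.} Write $R_0$ as the quotient of the power series ring on $H^1_{\mc L}(\ad\rho_0)$ by elements $F_1,\dots,F_\delta$ without linear terms. Suppose that $\kappa\in H^1_{\mc L}(\mf o)$ is orthogonal to $\mc B$ for the Hessian of every $F_k$. Then $\mc B$ and $\kappa$ define a homomorphism
\[
R_0\to(\Q_p\oplus\mc B^\vee)[\epsilon]/(\epsilon^2),
\]
so $\kappa$ lifts to the Selmer group of $Y$.

Apply Lemma \ref{duality}(1) to the three terms of \eqref{Y}. It shows that the classes that lift have codimension
\[
\nu h^2_{\mc L^+}(\mf a)-h^2_{\mc L^+}(Y)+h^2_{\mc L^+}(\mf o)=\nu\delta .
\]
So the $\nu\delta$ derivatives of the $F_k$ along a basis of $\mc B$ have independent linear terms. The maximal minors of this $\nu\times\delta$ matrix therefore generate an ideal of height $\nu-\delta+1\geq\delta+2$, unless $\delta=0$, when there is nothing to prove. By the Jacobian criterion, $R_0$ is a complete intersection of codimension $\delta$ that is regular in codimension one. It is thus a normal local ring, and so a domain.
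\end{proof}

\begin{cor}\label{domain}
For such $P$ and $Q$, the ring $R$ is a domain and $\dim R^{\mc Z}=g$. Its quotient $R^{\mr{ur}}$, on which the lift is unramified at $D$, is also a domain. Over $\Frac R^{\mr{ur}}$ the lift is absolutely irreducible, and $\phi_v$ has distinct eigenvalues for each $v\in D$.
\end{cor}

\begin{proof}
The reduced commuting variety in $\mf{gl}_9^2$ is a geometrically integral cone of dimension $90$, by the theorem of Motzkin--Taussky and Gerstenhaber. Let $(\mc O,\mf n)$ be the completion at the vertex of a product of $|D|$ copies.

Adding framings at $D$ replaces $R$ by a power series ring $\tilde R$ over it. By Lemma \ref{duality}(2), $\tilde R$ is a quotient of a power series ring over $\mc O$ by $\delta$ elements. By Proposition \ref{choice}(3), these form a regular sequence modulo $\mf n$, and $\tilde R/\mf n$ is a domain. So $\tilde R$ is flat over $\mc O$, and $\mr{gr}_{\mf n}\tilde R=\mr{gr}\,\mc O\otimes\tilde R/\mf n$ is a domain. Hence $R$ is a domain of dimension $\dim R_0+90|D|=g+1$.

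The same argument applies over the smooth locus $\tau_v=1$ in $\Spec\mc O$. It shows that $R^{\mr{ur}}$ is a domain in which the discriminant of each $\phi_v$ is nonzero. The other assertions follow from Proposition \ref{choice}(2) and Lemma \ref{graph}.
\end{proof}

\section{Level raising and level lowering}

We begin at a single degree one prime $v$ of $K$, whose residue characteristic $q$ is unramified in $K$ and prime to the level. In this discussion we suppress the Tate twist, which changes formulas only by powers of $q$.

Let $X$ have hyperspecial level at $v$. Let $X'$ be the cover classifying \emph{edges}, that is, inclusions of lattices $\Omega\subset\Omega'$ in $K_v^9$ with quotient of length one. Let $s,t\colon X'\to X$ be the source and the target. The operator $U$ sums over the edges $\Omega'\subset\Omega''$ with $\Omega''/\Omega$ cyclic, and $U^t$ is its transpose. The spherical Hecke algebra $\mc H$ acts at both levels, through the Bernstein centre. We have
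\begin{equation}\label{hecke1}
\Theta_v(U)=0,\qquad Us^*=q^8t^*,\qquad U^tU=q^7\bigl(1+(q-1)s^*s_*\bigr).
\end{equation}
If $\gamma$ is a root of $\Theta_v$, put $\Xi(y)=\Theta_v(y)/(y-\gamma)$, $i=\Xi(U)s^*$ and $j=s_*$. Then
\begin{equation}\label{hecke2}
ji=\Xi(q\gamma),\qquad ij\,\Xi(U)=\Xi(q\gamma)\,\Xi(U).
\end{equation}
The last two identities in \eqref{hecke1} are counts of hyperplanes. The others may be checked on a general unramified principal series. There the eigenvalues of $U$ are the roots of $\Theta_v$, and Macdonald's formula gives
\[
s_*U^ks^*=\sum_\gamma\gamma^k\prod_{\gamma'\neq\gamma}\frac{q\gamma-\gamma'}{\gamma-\gamma'}.
\]
The analogous identities hold in every rank. Passing from $v$ to $v^c$ dualizes lattices, and so exchanges $(s,U)$ with $(t,U^t)$.

We use the following facts about reduction modulo $v$. They are proved in \cite[III.4, IV.2]{HT} and \cite[\S3]{TY}; see \cite[\S4]{RSZ} for the moduli problems attached to $G$.
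\begin{itemize}
\item The variety $X$ has good reduction. Its non-ordinary locus $Z$ is a smooth divisor, and the complement $X^o$ is affine \cite{GN}.
\item The variety $X'$ has strictly semistable reduction $Y_0\cup Y_1$. On $Y_0$ the edge is the Frobenius isogeny of the one-dimensional $q$-divisible group. The map $s$ identifies $Y_0$ with the special fibre of $X$, and $Y_0\cap Y_1$ with $Z$. We put $Y_k^o=Y_k\smallsetminus Z$.
\item On the ordinary locus, Hecke operators act through the Levi subgroup $\mr{GL}_1\times\mr{GL}_8$. The first factor acts through the Frobenius $\Phi$, and the second acts on the \'etale part of the $q$-divisible group. Thus $\Theta_v(y)=(y-\Phi)\Theta^{\mr{et}}(y)$ there. By density $\Theta_v(\Phi)=0$ on $X$ as well \cite{Wed}.
\item Up to a universal homeomorphism, $Y_1^o\to X^o$ is the cover classifying edges for $\mr{GL}_8$. Up to powers of $q$, the operators $U,s^*,s_*$ and the polynomial $\Theta^{\mr{et}}$ on it are those for $\mr{GL}_8$.
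\end{itemize}

An edge in $Y_0^o$ has exactly one successor in $Y_0^o$, namely its Frobenius transform, and no other edge has one. So $U$ acts on the nearby cycles triangle
\begin{equation}\label{triangle}
R\Gamma_c(Y_0^o)\to R\Gamma(X'_{\overline K})\to R\Gamma(Y_1^o),
\end{equation}
and $U=\Phi$ on the first term. All of this holds with coefficients in any local system coming from the tower prime to $q$.

\begin{lemma}\label{vanishing}
At any level prime to $q_u$, and for any such coefficients, $\theta$ kills $H^k(X_{\overline K})$ for $k\neq8$.
\end{lemma}

\begin{proof}
Reduce modulo $u$. The operator $\Theta_u(\Phi)$ kills $H^*(X)$, $H^*(X^o)$ and $H^*_c(X^o)$. By the excision and Gysin sequences, both $\Theta_u(\Phi)^2$ and $\Theta_u(q_u\Phi)^2$ kill $H^*(Z)$. Hence so does $\theta$. Since $X^o$ is affine, $H^k(X)$ embeds in $H^k(Z)$ for $k<8$, and is a quotient of $H^{k-2}(Z)(-1)$ for $k>8$.
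\end{proof}

We now patch. Let $\Sigma=D\cup P\cup Q$ be as in Proposition \ref{choice}. At stage $n$, impose the edge level at $P\cup Q$ and Iwahori level at $D$. Let $\Delta_n$ be the $p$-part of the group of diamond operators, with one cyclic factor for each prime of $P$ and nine for each prime of $D$. Let $\Lambda_\infty$ be the power series ring over $\Lambda$ in $|P|+9|D|$ variables, which maps onto each $\Lambda[\Delta_n]$. For a finite $\Lambda_\infty$-module $N$, put
\[
\HH^k(N)=\varprojlim_a\ \up H^k_{\mr{ord},n}(N/\mf m_{\Lambda_\infty}^aN).
\]
The operation $\varprojlim\up$ is exact, because ultraproducts are countably saturated. So $\HH^*$ is a cohomological functor, by the Artin--Rees lemma. The same construction applies to the strata above and preserves their long exact sequences.

Let $\Lambda^{\mr{sym}}_\infty\subset\Lambda_\infty$ be the subring of series that are symmetric in the nine variables at each prime of $D$. Let $\T_n$ be the Hecke algebra at stage $n$, with coefficients in $\Lambda_\infty^{\mr{sym}}$, including $\mc H$ at $Q$. The representation $\rho_0$ defines a homomorphism $x\colon\up\T_n\to\Z_p$. We localize $\up\T_n$ at the kernel of $x$, henselize, and tensor all patched groups with the resulting ring. Let $\HH$ be the module obtained in this way from $\HH^8(\Lambda_\infty)$. The same definitions apply when some of the auxiliary level is omitted.

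\begin{lemma}\label{patched}
\leavevmode
\begin{enumerate}
\item The module $\HH$ is flat over $\Lambda_\infty$. The localization of $\HH^k(N)$ is $\HH\otimes N$ for $k=8$, and is zero otherwise.
\item Any relation among Hecke and Galois operators that holds at each stage on the classical eigenspaces holds on $\HH$.
\item The Hecke action factors through a henselian local $\Q_p$-algebra $\mc T$ with finitely generated maximal ideal $\mf m$. This algebra carries a pseudocharacter of $\up\Gamma_K$ lifting $\tr\rho_0$, which satisfies every identity common to the classical $\tr\rho_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element $\theta$ has become a unit. By Lemma \ref{vanishing}, only $\HH^8$ survives, and it is therefore an exact functor of $N$.

(2) Suppose that an operator $a_n$ kills the classical eigenspaces. Dominant weights are Zariski dense, so the image of $\theta a_n$ on $\Ho^8(\Lambda[\Delta_n])$ is $\Lambda$-torsion. Torsion comes from degree $7$, so it is killed by $\theta$. For cyclic $N$, the cokernel of $\Ho^8(\Lambda[\Delta_n])\to\Ho^8(N)$ embeds in a group of degree $9$. Hence $\theta^3a_n$ kills $\Ho^8(N)$.

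(3) Let $T_n$ be the image of $\T_n$ in the product of copies of $\Qpb$ indexed by the classical eigensystems. It is finite over $\Lambda$ and carries a continuous determinant. Its local factor at the reduction of $\rho_0$ is a quotient of $\Z_p[[X_1,\dots,X_a]]$ with $a$ independent of $n$, because $|\Sigma|$ is fixed \cite[\S2]{NT}.

Divide $\up T_n$ by the sequences of scalars tending to zero, which kill $\HH$. Let $\mc T$ be the henselization of the quotient at $x$. Its maximal ideal is generated by the elements $X_k-x(X_k)$. By the Chebotarev theorem its pseudocharacter reduces to $\tr\rho_0$. For the same reason, the localization is unaffected by including or omitting unramified Hecke operators at auxiliary primes. (That $\mc T\neq0$ follows from Proposition \ref{raising}.)
\end{proof}

We need the Cayley--Hamilton identity on $\HH$ for the whole group algebra, whereas the congruence relation gives it only for group elements. The next lemma bridges the gap. It is in the spirit of \cite{BLR} and \cite{Nek}.

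\begin{lemma}\label{CH}
Let $\rho$ and $\sigma$ be finite-dimensional representations of a group $\Gamma$ over $k=\Qpb$, and write $\Theta_a$ for the characteristic polynomial of $\rho(a)$. Assume that $\Theta_\gamma(\sigma(\gamma))=0$ for all $\gamma\in\Gamma$. Assume also that, for some $\tau\in\Gamma$, the monomials of degree $\dim\rho$ in the eigenvalues of $\rho(\tau)$ are distinct. Then $\Theta_a(\sigma(a))=0$ for all $a\in k[\Gamma]$.
\end{lemma}

\begin{proof}
Let $\mc A$ be the image of $k[\Gamma]$ in $\End(\rho\oplus\sigma)$. Let $e_i\in\mc A$ be the eigenprojectors of $\tau$, and let $a_{ii}$ denote the diagonal entries of $\rho(a)$. The identity $\Theta_{\gamma t\gamma'}(\gamma t\gamma')=0$ is homogeneous of degree $\dim\rho$ in $t=\sum t_ie_i$. It holds when $t$ is a power of $\tau$, so it holds for all $t$. Iterating, we get $\Theta_\gamma(\gamma)=0$ on the algebraic group $\mathbf G\subset\mc A^\times$ generated by $\Gamma$ and the torus $\mathbf T$ of invertible $t$.

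Let $\gamma\in\mathbf G$. The polynomial $\Theta_{\gamma t}$ has degree one in each $t_i$, and its constant term is a nonzero multiple of $\prod t_i$. So its irreducible factors are distinct and involve disjoint sets of the $t_i$. The characteristic polynomial of $\gamma t$ on $\rho\oplus\sigma$ is a product of powers of these factors. Comparing determinants, the factor involving $t_i$ has exponent $\mr{rank}\,e_i$. Comparing traces and using linearity, $\tr(ae_i)=a_{ii}\,\mr{rank}\,e_i$ for all $a\in\mc A$. So each $a\in e_i\mc Ae_i$ has the single eigenvalue $a_{ii}$ on the image of $e_i$.

If $\gamma_{ii}\neq0$, then $\gamma_{ii}$ is a simple root of $\Theta_{\gamma e_i}$, so $e_i\gamma e_i=\gamma_{ii}e_i$. By density this holds on the identity component $\mathbf G^0$. Hence the Lie algebra is $\mf g=\bigoplus ke_i\oplus\bigoplus_{i\neq j}e_i\mf ge_j$. It is closed under multiplication, since a product of two off-diagonal elements is a commutator or a multiple of some $e_i$. So $\mf g$ contains $\mathbf G^0$, and $\mc A$ is spanned by products $zn$ with $z\in e_i\mf ge_j$ and $n\in\mathbf G$ normalizing $\mathbf T$.

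We claim that such a product $b=zn$ is a scalar if it lies in $e_i\mc Ae_i$. For $i=j$ this was shown above. Otherwise let $l$ be the length of the cycle of $n$ through $i$, and work on the sum of the corresponding eigenspaces. There $n^l$ is a scalar. Transport $b$ around the cycle by $n$. Then $\gamma=(1+z)nt$ is a companion matrix over $k[b]$, with $\gamma^l-t_ib\gamma^{l-1}\in k^\times$. So $b$ is a polynomial in $\gamma$. For general $t$ the element $\gamma$ is semisimple. Hence $b$ is semisimple, and so it is a scalar.

Thus $e_i\mc Ae_i=k$ for all $i$, and $\mc A$ is a generalized matrix algebra with trace $\tr\rho$. Such an algebra is Cayley--Hamilton \cite[\S1.3]{BC}.
\end{proof}

Apply the lemma to a classical eigenspace on which $\Delta_n$ acts by a character, with $\tau=\tau_v$ for some $v\in D$. The eigenvalues of $\rho_z(\tau_v)$ are given by the nine diamond operators at $v$. So the Cayley--Hamilton identity holds on all classical eigenspaces after multiplication by a fixed nonzerodivisor of $\Lambda_\infty$, namely the product of the differences of the monomials. By Lemma \ref{patched}, it holds on $\HH$. It then holds at the lower levels, whose patched modules are subquotients of $\HH$.

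Let $\mc E$ be the Cayley--Hamilton quotient of $\mc T[\up\Gamma_K]$. By \cite[Theorem 1.4.4]{BC} it is a generalized matrix algebra. So each constituent $b$ of $\rho_0$ has a primitive idempotent $e_b$, unique up to conjugacy, with $e_b\mc Ee_b=\mc T$. The projector onto a simple eigenvalue of $\phi_v$ that belongs to $b$ is such an idempotent. We will use the following consequence.

\begin{itemize}
\item[$(*)$] Let $\rho$ be a lift of $\rho_0$ to a domain over $\mc T$, compatible with the pseudocharacter, and let $I$ be a set of constituents of $\rho_0$. Suppose that $\rho$ is a direct sum of generically absolutely irreducible representations, each containing a member of $I$ in its reduction. Then the two-sided ideal generated by the $e_b$, $b\in I$, contains an element $\kappa\in\mc T$ that is nonzero in the domain.
\end{itemize}

Indeed, for each constituent $a$ there is a $b\in I$ such that the ideal $e_a\mc Ee_b\mc Ee_a\subset\mc T$ has nonzero image. Take $\kappa$ in the product of these ideals.

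For $v\in P\cup Q$, the operator $U_v$ is killed by the characteristic polynomial of $\phi_v$, which has a simple root $\ta\in\mc T$. From now on we pass to the direct summand on which $U_v=\ta$. For $Q'\subset Q$, write $\HH(Q',D)$ for the resulting module with hyperspecial level at $Q\smallsetminus Q'$. Write $\HH(Q')$ if the level at $D$ is hyperspecial too.

Take $\gamma=\ta$ in \eqref{hecke2}. At $v\in P$ the element $\Xi(q\ta)$ is a unit. So dividing by the diamond variable at $v$ gives the module of hyperspecial level at $v$. At $v\in Q$ we get maps $i_v$ and $j_v$ that raise and lower the level, and both of their composites are unit multiples of $x_v$.

\begin{prop}\label{ihara}
Let $v\in Q'$ have type $a\to b$. Let $\HH_1$ be $\HH(Q',D)$ or $\HH(Q')$, and let $\HH_0$ be the same module with $v$ removed from $Q'$.
\begin{enumerate}
\item If $e_a$ and $e_b$ are the projectors of $\phi_v$ for $\tb$ and $\ta$, there is an exact sequence
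\[
0\to e_a\HH_0\xrightarrow{\ i_v\ }e_a\HH_1\xrightarrow{\ \tau_v-1\ }e_b\HH_1\xrightarrow{\ j_v\ }e_b\HH_0\to0 .
\]
\item Let $e$ be $e_b$ or $e_{a^\vee}$. Then $e$ kills $\coker j_v$, and $e\ker j_v$ lies in the $\mc E$-submodule generated by $(\tau_v-1)\HH_1$ and $(\tau_{v^c}-1)\HH_1$. In particular, $j_v$ is surjective on $e_\psi$-parts.
\end{enumerate}
\end{prop}

\begin{proof}
(1) All groups in this proof are patched and localized. Since $X^o$ is affine and $X$ has cohomology only in degree $8$, the divisor $Z$ has cohomology only in degree $7$. So we have exact sequences
\begin{gather*}
0\to\HH^7(Z)\to\HH^8_c(X^o)\to\HH_0\to0,\\
0\to\HH_0\to\HH^8(X^o)\to\HH^7(Z)(-1)\to0 .
\end{gather*}
Take the part of \eqref{triangle} on which $U=\ta$. On the first term this forces $\Phi=\ta$. On the third term $\Theta^{\mr{et}}(U)=0$, so there $\Phi$ has no $\ta$-eigenspace.

It follows that $e_b\HH_1$ is the $\ta$-eigenspace of $\Phi$ in $\HH^8_c(X^o)$, and that $j_v$ is the natural map on it. So $j_v$ is onto $e_b\HH_0$, and its kernel is the $\ta$-part of $\HH^7(Z)$.

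It also follows that $e_a\HH_1$ is the part of $\HH^8(Y_1^o)$ where $U=\ta$ and $\Phi=\tb$. On this part $\Theta^{\mr{et}}=\Theta_v/(y-\tb)$, which has no root congruent to $q\ta$. By \eqref{hecke2} for $\mr{GL}_8$, the map $s_*$ identifies $e_a\HH_1$ with the $\tb$-eigenspace in $\HH^8(X^o)$. Under this identification $i_v$ is a unit multiple of restriction. So $i_v$ is injective on $e_a\HH_0$, and the residue map identifies its cokernel with the $\tb$-part of $\HH^7(Z)(-1)$. This is again the $\ta$-part of $\HH^7(Z)$.

Finally, in a semistable reduction with two components, $\tau_v-1$ is, up to a unit, the composite
\[
\HH^8(X')\to\HH^8(Y_1^o)\to\HH^7(Z)(-1)\cong\HH^7(Z)\to\HH^8_c(Y_0^o)\to\HH^8(X').
\]
Residues commute with $s_*$, so this proves (1).

(2) For $e_b$ the assertion follows from (1). Let $\mc M$ be the $\mc H$-module of Hecke operators spanned by the $s_*U^k$. The operators $s_*U^ks^*$ lie in $\mc H$, so \eqref{hecke1} shows that $\mc M$ is also spanned by the $t_*(U^t)^k$. Thus the map
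\[
\HH^8(X')\to\Hom_{\mc H}(\mc M,\HH_0)
\]
is the same for $v$ and for $v^c$. Decompose it by the nine eigenvalues of $U$. By \eqref{hecke2}, it is the direct sum of $j_v$ and eight isomorphisms. Therefore $j_v$ and $j_{v^c}$ have the same kernel in $\HH^8(X')$, and isomorphic cokernels. Now apply (1) to $v^c$ and project to $\HH_1$. The last assertion holds because one of $b$ and $a^\vee$ is $\psi$.
\end{proof}

\begin{prop}\label{raising}
The module $M=e_\psi\HH(Q,D)/(x_v:v\in Q)$ is flat over $\Lambda_\infty$, and $M\neq\mf mM$.
\end{prop}

\begin{proof}
For $J\subset Q$, form the total complex $\mc K_J$ of the cube of modules $\HH(Q',D)$. Use the maps $j_v$ for $v\in J$ and $i_v$ for $v\notin J$, and put $\HH(Q,D)$ in degree $0$. If $v\notin J$ has type $a\to b$, Proposition \ref{ihara}(1) gives a quasi-isomorphism
\[
e_a\mc K_J\simeq e_b\mc K_{J\cup\{v\}}.
\]
As $Q$ is balanced, we can run through it in pairs of types $\psi\to b$ and $b\to\psi$. This gives $e_\psi\mc K_\emptyset\simeq e_\psi\mc K_Q$. Both are complexes of flat modules, the first in degrees $\leq0$ and the second in degrees $\geq0$. So $H^0(e_\psi\mc K_\emptyset)$ is flat. Since $j_v$ is surjective on $e_\psi$-parts, the image of $i_v$ equals the image of $i_vj_v$, which is that of $x_v$. Thus $H^0(e_\psi\mc K_\emptyset)=M$.

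By the same surjectivity, $M/\mf mM$ maps onto $e_\psi\HH(\emptyset,D)/\mf m$. We show that this is nonzero by exhibiting classical forms.

Move $f_n$ and $E_2$ in their Hida families of parallel weight, to forms $f_n'$ and $h_n$ that are congruent to them modulo $p^n$. Let $\psi_n$ be a power of $\psi$ congruent to $\psi$ modulo $p^n$. Arrange that the new weights tend $p$-adically to the old ones, that $h_n$ has weight greater than $2$, and that $f_n'$ and then $\psi_n$ have much larger weights. The form $f_n'$ has a base change to $F$ by \cite{Die}. Using the tensor product of \cite{Rkn}, we obtain over $K$ the unitary isobaric representation
\[
\Pi_n=(E_1\boxtimes f_n')\boxplus(h_n\boxtimes E_3)\boxplus\psi_n .
\]
Its three summands are cuspidal and conjugate self-dual. It is regular algebraic and ordinary, and it is Iwahori-spherical at $D$. Its eigensystems tend to $x$, because $V_1(m+1)\otimes(1\oplus\eps^{-w})=B_-\oplus B_+$.

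We apply the multiplicity formula of \cite[Theorem 1.7.1]{KMSW}. Realize $G$ by the Hermitian space that has trivial invariant at every finite place and signatures $(8,1),(0,9),(9,0),\dots,(9,0)$. At the finite places take the generic member of the packet; its character is trivial. At a real place, a discrete series assigns each of the nine ordered weights to the positive or the negative part of the signature. Its character takes the value $(-1)^{k-1}$ or $(-1)^k$ on the $k$th weight accordingly \cite{MR}.

The factors $(-1)^{k-1}$ cancel in the product over all real places, since $d$ is even. The place of signature $(0,9)$ then contributes $(-1)^4,(-1)^4,-1$ on the three summands. The place of signature $(8,1)$ contributes $-1$ on the summand containing its one negative weight. So exactly one discrete series is automorphic, and it has multiplicity one.

Hence $\Gamma_K$ acts on the corresponding part of $H^8$ by a character. By the congruence relation, each value of this character is an eigenvalue of the Galois representation of $\Pi_n$. Multiplying by general commutators shows that the character is $\psi_n$. We obtain surjections $\Ho^8(\xi_n)\to\Z_p$ on which $\Gamma_K$ acts by $\psi_n$, with weights $\xi_n\to\xi_0$. By Lemma \ref{vanishing}, their limit is a nonzero map $e_\psi\HH(\emptyset,D)/\mf m\to\Q_p$.
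\end{proof}

\begin{prop}\label{support}
There are a homomorphism $\mc T\to R$, compatible with traces and with the characters $\chi_i$, and a nonzero $\mc T$-linear map $e_\psi\HH(Q,D)\to R$.
\end{prop}

\begin{proof}
Let $T$ be a domain quotient of the completion of $\mc T/\Ann M$. We claim that $T$ is a quotient of $R^{\mc Z}$, compatibly with traces and the $\chi_i$.

Grant this for the moment. By Corollary \ref{domain}, we have $\dim T\leq g$, with equality only if $T=R^{\mc Z}$. The local ring of $\Lambda_\infty^{\mr{sym}}$ at $x$ is regular of dimension $g$, and $M$ is flat over it. So Lemma \ref{solid} gives the proposition.

To prove the claim, note that the quotient of $T[\up\Gamma_K]$ by the kernel of the trace form is a finite $T$-module. Choose group elements $\gamma_1,\dots,\gamma_a$ that span it. The traces of words in the $\gamma_k$ and $\gamma_k^*$ define a $T$-point of the invariant-theoretic quotient $M_9^a/\!/\mr O_9$, since they do so for each classical $\rho_z$ \cite{Pro}.

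Take the closed orbit above the generic point of $\Spec T$, and let $\mc Y\subset M_9^a\times\Spec T$ be its reduced closure. It carries a polarized representation $\rho$ with the given trace, and $\rho$ kills the kernel of the trace form. The scheme $\mc Y$ is closed and invariant, so it contains the closed orbit over the closed point, which is that of $\rho_0$. Let $\mc O$ be its completed local ring at $\rho_0$. This ring is reduced and contains $T$.

By the Artin--Rees lemma, the entries of $\rho$ in an Artinian quotient of $\mc O$ are linear functions of the traces $\tr(\gamma\gamma_k)$ modulo a power of $\mf m$. These traces are continuous on $\Gamma_\Sigma$, because the rings $T_n$ have boundedly many generators. So $\rho$ is a continuous lift of $\rho_0$. We check its local conditions.
\begin{itemize}
\item Above $p$, the identities \eqref{ordinary} hold for $\rho$. Choose $g_0$ at which the $\chi_i$ take distinct values modulo $\mf m$. Put $g_k=g_0$ for all indices but one. The second identity then says that $\rho$ is triangular in an eigenbasis of $g_0$, with diagonal $(\chi_i)$.
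\item At a place of bad reduction, inertia in $\rho_z$ is unipotent, and the rank of each $(\tau-1)^k$ is at most its rank in $\rho_0$. For semisimple representations these are conditions on the pseudocharacter. So they hold on $\mc Y$. Over the local ring $\mc O$, the images of the $(\tau-1)^k$ are then direct summands, and $\tau$ is conjugate to a constant.
\item Let $v\in P\cup Q$. If $\rho_z$ is ramified at $v$, it has conductor one. Then $U_v$ acts by the eigenvalue of $\phi_v$ on the image of $\tau_v-1$, as one sees from the Jacquet module. So $\tr((\phi_v-\ta)(\tau_v-1)\gamma)$ kills $M$ for all $\gamma$. The element $x_v$ kills $M$ for $v\in Q$ by definition.
\item At $v\in D$, the elements $\phi_v$ and $\tau_v$ commute, and $\mc O$ is reduced.
\end{itemize}
We get a homomorphism $R\to\mc O$. It carries $R^{\mc Z}$ onto the closed subalgebra generated by traces. That subalgebra contains the values of the $\chi_i$, by Hensel's lemma, so it is $T$.
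\end{proof}

\begin{proof}[Proof of Theorem \ref{automorphy}]
Suppose that $t_0\in\T$ kills $\Ho^8(\Lambda)$ but is nonzero in $C[[y_1,\dots,y_d]]$. Choose $P$ as in Proposition \ref{choice}. The module $\HH(\emptyset)$ depends only on $P$. It is flat over $\Lambda[[T_v:v\in P]]$, where the $T_v$ are the diamond variables. Its fibre at $x$ is part of the cohomology at the original level, and so is finite-dimensional.

Complete this ring at $x$. Then $\HH(\emptyset)$ completes to a free module of some finite rank $k$. Let $\Psi$ be the characteristic polynomial of $t_0$ on that module. It is congruent to $y^k$ modulo the $T_v$. So the image $t$ of $\Psi(t_0)$ in $C_P$ specializes to $t_0^k$ in $C[[y_1,\dots,y_d]]$, and $t\neq0$.

Choose $Q$ for this $t$, and put $C'=C_P/(x_v:v\in Q)$. The lift $\rho'\oplus\psi_P$ defines a homomorphism $R^{\mr{ur}}\to C'$. We will construct a nonzero $\mc E$-linear map $\HH(\emptyset)\to C'^9$. Such a map extends to the completion, so its image is killed by $t$. This contradicts Proposition \ref{choice}(1).

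\emph{Lowering the level at $D$.} Proposition \ref{support} and Lemma \ref{specialize} give a nonzero map $\lambda\colon e_\psi\HH(Q,D)\to R^{\mr{ur}}$. The elementary symmetric functions of the diamond variables at $D$ vanish in $R^{\mr{ur}}$. After composing $\lambda$ with a monomial in these variables, we may assume that it factors through the module of Iwahori level at $D$.

Since $q=1$, the Iwahori--Hecke algebra at $v\in D$ acts through $\Q_p[\Z^9]\rtimes S_9$. Its centre acts through the characteristic polynomial of $\phi_v$. A power of the discriminant lies in the two-sided ideal generated by the spherical idempotent, and the discriminant is nonzero in $R^{\mr{ur}}$. So some Hecke translate of $\lambda$ is nonzero on spherical vectors. Doing this at each $v\in D$, we get a nonzero map $\lambda\colon e_\psi\HH(Q)\to R^{\mr{ur}}$.

\emph{Passing to Galois modules.} Let $\rho$ be the lift over $R^{\mr{ur}}$, and let $\omega$ generate the image of $\rho(e_\psi)$. By $(*)$ there is an element $\kappa=\sum a_ke_\psi b_k$ of $\mc T$ that is nonzero in $R^{\mr{ur}}$. Define
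\[
\mu(h)=\sum_k\lambda(e_\psi b_kh)\,\rho(a_k)\omega .
\]
Using $e_\psi\mc Ee_\psi=\mc T$, one finds $\kappa\mu(ah)=\kappa\rho(a)\mu(h)$ for $a\in\mc E$, and $\mu(e_\psi h)=\kappa\lambda(e_\psi h)\omega$. So $\mu$ is $\mc E$-linear and nonzero. Lemma \ref{specialize} gives a nonzero $\mc E$-linear map $\mu\colon\HH(Q)\to C'^9$.

\emph{Lowering the level at $Q$.} Let $v\in Q$ have type $a\to b$. One of $b,a^\vee$ is $\psi$, and the other is a constituent of $\rho_0'$. So $(*)$, applied to $\rho'\oplus\psi_P$, gives an element $\kappa\in\mc T$ that is nonzero in $C'$ and lies in the ideal generated by $e_b$ and $e_{a^\vee}$.

The target of $\mu$ is unramified at $v$ and $v^c$. By Proposition \ref{ihara}(2), $\mu$ kills $\kappa\ker j_v$, and hence $\ker j_v$. By the same proposition, $\kappa$ kills $\coker j_v$. So $h\mapsto\mu(j_v^{-1}(\kappa h))$ is a well-defined nonzero map on $\HH(Q\smallsetminus\{v\})$. Removing the primes of $Q$ one at a time completes the proof.
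\end{proof}

It remains to move from the unitary group to the orthogonal group.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $H^1_f(F,W)\neq0$, and take $\rho'$ and $C$ from Proposition \ref{family}. Let $\mf B\subset C[[y_1,\dots,y_d]]$ be the subring generated by the image of $\T$ and the values of $\psi^{\mr{univ}}$. By Theorem \ref{automorphy}, it is a domain that is finite over $\Lambda$.

The relations $\chi_{9-i}=\chi_i^{-1}$, for $i\leq4$, show that $\Lambda\to\mf B$ factors through a power series ring $\Lambda_0$ over $\Z_p$ in $5d$ variables. By Proposition \ref{family}, the completion of $\mf B[1/p]$ at $x$ has dimension at least $5d$. So $\Lambda_0\to\mf B$ is injective.

Choose dominant points of $\Lambda_0$ whose Hodge--Tate weights have gaps at least $2$ and tend in $\widehat\Z$ to those of $\xi_0$. They may be taken outside any given proper closed subset. Since $\mf B$ is a domain and $\Lambda_0$ is normal, they lift to points $z$ of $\mf B$ that tend to $x$. Eventually $z(\theta)\neq0$, so $z$ is classical, by Lemma \ref{vanishing}. We have $\rho_z=\rho_z'\oplus\psi_z$, where $\rho'_z$ is orthogonal of determinant one and crystalline. By avoiding a closed subset, we may assume that $\rho_z'$ is irreducible.

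The self-duality of $\rho_z'$ gives $\Pi_z^\vee\boxplus\psi_z\cong\Pi_z\boxplus\psi_z^{-1}$. By \cite{JS}, it follows that $\Pi_z=\Pi_z'\boxplus\psi_z$. The representation $\Pi_z'$ is cuspidal, because $\rho_z'$ is irreducible. It is self-dual and conjugate self-dual, so it descends to $F$.

The Galois representation of the descent is orthogonal, with multiplier trivial on $\Gamma_K$. This multiplier is totally even \cite{BCsign}, so it is trivial. At each real place the parameter of the descent is a sum of four distinct irreducible orthogonal planes. So the descent is self-dual of orthogonal type. Its central character is totally even and trivial over $K$, and hence trivial.

Let $H$ be the special orthogonal group over $F$ of the positive definite even unimodular lattice of rank eight. It is compact at infinity and split at all finite places. By Ta\"ibi's multiplicity formula \cite{Tai}, the descent is the parameter of an automorphic representation $\pi_z$ of $H$; there is no sign condition, since the parameter is cuspidal.

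The $\pi_z$ have a common tame level, because their parameters have only finitely many restrictions to inertia. Above $p$ they are unramified, and they are ordinary for the operator attached to the regular cocharacter $(3,2,1,0)$. This operator is insensitive to the outer automorphism. The highest weights of the $\pi_z$ tend $p$-adically to $(m-2,m-2,0,0)$ at every real place, and this weight is dominant because $m\geq2$.

By Hida's control theorem for $H$, the ordinary eigensystems of a fixed tame level and dominant weight are exactly the points above that weight of one finite algebra over the Iwasawa algebra. So the limit of the $\pi_z$ is the eigensystem of an automorphic representation of $H$. Its Satake parameter below $u$ is $\rho_0'(\mr{Frob}_u)$.

No two eigenvalues of this matrix have ratio $q_u$. So, by \cite{Tai} again, it is the Satake parameter of an isobaric sum of unitary cuspidal representations. By \cite{JS}, its eigenvalues have absolute value less than $q_u^{1/2}$. But the eigenvalues on $B_+$ have absolute value $q_u^{w/2}$. This contradiction shows that $H^1_f(F,W)=0$.
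\end{proof}

\section{Consequences and further questions}

\begin{cor}
Keep the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item The weak Leopoldt conjecture holds for $V$ over $F(\mu_{p^\infty})$.
\item If the $E_i$ are modular, then for all $r\geq5$,
\[
\mr{ord}_{s=4-r}L(V,s)=\dim H^1_f(F,V(r))=4[F:\Q].
\]
\end{enumerate}
\end{cor}

\begin{proof}
The Iwasawa cohomology group $H^2$ is finitely generated, and its specializations are the groups $H^2(\Gamma_{F,S},V(r))$. Every component of the Iwasawa algebra contains a twist with $r\geq5$, so this module is torsion. This is (1).

For (2), the local groups $H^1_f(F_v,W)$ vanish, so $H^1_f(F,V(r))=H^1(\Gamma_{F,S},V(r))$. The order of vanishing is read off from the functional equation of the triple product $L$-function, whose factor at each real place is $\Gamma_{\mathbb C}(s)\Gamma_{\mathbb C}(s-1)^3$.
\end{proof}

Vanishing can be checked after any totally real extension. So the vanishing statements of Theorem \ref{main} also hold for twists of $V$ by totally even Artin representations. They hold as well for the tensor induction of an elliptic curve over a totally real cubic field, provided that its three conjugates satisfy the hypotheses. This is the representation attached to the curve in the middle cohomology of a Hilbert modular threefold.

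We do not treat $r=3$ or $r=4$. Vanishing is predicted there too, although these twists lie outside Jannsen's range. In both cases $W$ has a Hodge--Tate weight equal to zero, and the weight $(m-2,m-2,0,0)$ is not dominant. One would presumably need coherent cohomology in place of the definite group $H$.

Ordinarity is used to pass between the unitary and orthogonal groups in families. An analogue of Proposition \ref{ihara} for orthogonal Shimura varieties might allow one to work in a fixed weight, and so at every prime. Finally, our argument takes place in characteristic zero and gives no bound for the order of the integral $H^2$. Question (3) of the introduction remains open for $V$.

\end{document}
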